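\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\bv}{\mathbf v}
\newcommand{\Hs}{H^{\sharp}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}

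\begin{document}

\title[Interaction-induced delocalization]{Interaction-induced delocalization for the two-dimensional multi-particle Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two-body interactions can produce dynamical delocalization in the Anderson model on $\Z^2$, without a magnetic field or spin-orbit coupling. We construct a real, even, finite-range pair potential with hard walls such that, at every sufficiently weak disorder, three particles have an energy with upper transport exponent at least $1/2$. For more than three particles such energies fill an interval. We also obtain such an energy for four distinguishable particles with bounded finite-range pair potentials. In both cases a bound cluster can return to its position with three labels permuted cyclically, and this gives it a band with nonzero Chern number although the Hamiltonian is real.
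\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantum particle in a planar random potential is expected to be localized at all energies, however weak the disorder, provided there is no magnetic field or spin-orbit coupling \cite{AALR}. A proof of the spectral part of this prediction, for uniformly distributed potentials, appears in the recent preprint \cite{O2}. One may ask whether a fixed number of interacting particles must be localized as well. The theory of multi-particle Anderson models gives a positive answer at large disorder, at the bottom of the spectrum, and for weak interactions when the one-particle model is completely localized \cite{CS,AW,KN1,KN2}.

Germinet and Klein \cite{GK} described the metal-insulator transition in terms of transport exponents. Klein, Nguyen and Rojas-Molina \cite{KNR} carried this description over to two particles, at energies where one particle is localized. Their theorem says what happens at a multi-particle mobility edge, but not whether an interaction can create one. In physics this question goes back to Dorokhov, Shepelyansky and Imry \cite{Do,Sh,Im}, who argued that interacting particles can travel together much farther than each can alone. For the plane, a two-particle transition was reported in \cite{OC} and disputed in \cite{SO}. The proofs of delocalization in Euclidean space that are closest to our setting concern a single particle, either with broken time-reversal symmetry \cite{GKS,PRR} or in dimension at least three \cite{O3}.

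In this paper we show that pair interactions can create metallic energies in the Anderson model on $\Z^2$. The kinetic energy is the usual Laplacian, all particles feel the same i.i.d.\ potential, and the interaction is multiplication by a real sum of finite-range pair potentials. Theorem~\ref{thm3} treats three particles with a single even pair potential that has hard walls; it applies to spin-$\frac12$ fermions. Theorem~\ref{thm4} treats four distinguishable particles with bounded pair potentials. We know of no earlier proof that two-body forces delocalize particles in the Anderson model on $\Z^2$.

The mechanism is a sliding puzzle. Three particles on the boundary of a square can be moved, one step at a time, until they occupy their original sites in cyclically permuted order. Cyclic relabeling commutes with the Hamiltonian for every realization of the potential. In the subspace where it acts as $e^{2\pi i/3}$, the loop just described carries a phase, and the bound triple moves as if it were in a periodic magnetic field. Time reversal does not prevent this, since it maps that subspace to a different one. We design pair potentials for which the triple has a band with Chern number $\pm2$.

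Several ingredients are borrowed. The passage from a jump of the Chern number to delocalization is due to Bellissard, van Elst and Schulz-Baldes \cite{BES}, and to Germinet, Klein and Schenker \cite{GKS} for transport exponents. The use of strong interactions to select an effective lattice for a bound state, including lattices with topological bands, appears in \cite{SPGD}; see \cite{VDMB} for pairs that move where single particles cannot. Our final two-band matrix is of the type introduced in \cite{QWZ}. What is new here is that the flux comes from the labels of the particles, and that the required lattice can be realized by pair potentials.

Our results have limits. The interactions are specially designed and the disorder is weak. We bound upper transport exponents, and make no claim about continuous spectrum. Each theorem drops one of two standing assumptions of \cite{KNR}: Theorem~\ref{thm3} drops boundedness of the interaction, and Theorem~\ref{thm4} drops its invariance under all permutations. When both are kept, we prove only that localization bounds cannot be uniform in the interaction (Corollary~\ref{corwall}).

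Section~\ref{S:main} contains the definitions and the main results. The interactions are constructed in Section~\ref{S:constr}, and the Chern number is computed in Section~\ref{S:chern}. In Section~\ref{S:deloc} we add the disorder and complete the proofs. Two appendices record a Wegner estimate and a lemma on Schur complements.

\section{Main definitions and results}\label{S:main}

\begin{definition}\label{defmodel}
The $n$-particle Anderson model on $\Z^2$ at disorder $\lambda>0$ is
\begin{equation}
H^{(n)}=-\Delta^{(n)}+\lambda V_\omega^{(n)}+U ,
\end{equation}
where:
\begin{enumerate}[(i)]
\item $(-\Delta^{(n)}\psi)(\x)=4n\psi(\x)-\sum_{|\x'-\x|_1=1}\psi(\x')$ for $\x\in(\Z^2)^n$.
\item $V^{(n)}_\omega(\x)=\sum_j\omega_{x_j}$, and the $\omega_x$, $x\in\Z^2$, are i.i.d.\ with a bounded density $\rho$ supported in $[0,1]$.
\item $U(\x)=\sum_{i<j}U_{ij}(x_i-x_j)$, where each $U_{ij}\colon\Z^2\to[0,\infty]$ vanishes outside a finite set.
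\end{enumerate}
If $U$ takes the value $\infty$, then $H^{(n)}$ is the compression of this expression to $\ell^2(\{U<\infty\})$. The interaction is \emph{symmetric} if all $U_{ij}$ equal one even function $\widetilde U$, and \emph{bounded} if all $U_{ij}$ are finite.
\end{definition}

Thus $H^{(n)}$ is a bounded real symmetric operator. The interactions in \cite{KN1,KNR} are symmetric and bounded.

We write $\norm{\cdot}$ for the maximum norm on $\Z^2$, set $\scal t=\sqrt{1+|t|^2}$, and let $\dist_H(\x,\y)$ be the Hausdorff distance between the sets of particle positions. This is the smallest of the three distances used in \cite{KNR}, so our lower bounds hold for the other two as well. For $p\ge0$ and real $g\in C_c^\infty(\R)$ let
\begin{align}
\mathbf M^{(n)}(p,g,t,\y)&=\E\sum_{\x}\scal{\dist_H(\x,\y)}^p\,
\bigl|\scal{\delta_\x,e^{-itH^{(n)}}g(H^{(n)})\delta_\y}\bigr|^2,\\
\cM^{(n)}(p,g,T,\y)&=\frac2T\int_0^\infty e^{-2t/T}\,\mathbf M^{(n)}(p,g,t,\y)\,dt .
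\end{align}
Both are invariant under translations of $\y$. The local upper transport exponent of \cite{GK,KNR} is
\[
\beta^+(E)=\sup_{p>0}\,\inf_{I\ni E}\,\sup_{0\le g\in C_c^\infty(I)}\,
\limsup_{T\to\infty}\frac{\log\sup_\y\cM^{(n)}(p,g,T,\y)}{p\log T},
\]
where $I$ runs over open intervals.

\begin{definition}
The set $\Sigma^{(n)}_{\rm D}$ consists of the energies $E$ such that
\begin{equation}\label{diff}
\limsup_{T\to\infty}\,T^{-\alpha}\sup_\y\cM^{(n)}(p,g,T,\y)=\infty
\end{equation}
whenever $p>2$, $0\le\alpha<\frac p2-1$, and $g(E)\ne0$.
\end{definition}

If $E\in\Sigma^{(n)}_{\rm D}$, then $\beta^+(E)\ge\frac12$, the diffusive value. In particular, dynamical localization fails in every neighborhood of $E$.

\begin{theorem}[Symmetric interaction]\label{thm3}
There are $\lambda_0>0$ and a pair potential $\widetilde U\colon\Z^2\to[0,\infty]$, invariant under rotation by $\pi/2$, with the following properties. It is infinite exactly when $\norm r\le5$ or $\norm r=9$, it vanishes for $\norm r\ge10$, and the three-particle model with this symmetric interaction satisfies
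\[
\Sigma^{(3)}_{\rm D}\ne\emptyset\quad\text{for all }0<\lambda\le\lambda_0 .
\]
\end{theorem}

\begin{theorem}[Bounded interaction]\label{thm4}
There are $\lambda_0>0$ and functions $u,w\colon\Z^2\to[0,\infty)$, vanishing for $\norm r>8$, such that the four-particle model with interaction
\begin{equation}\label{U4}
U(x_0,x_1,x_2,x_3)=u(x_2-x_1)+u(x_3-x_2)+u(x_1-x_3)+\sum_{j=1}^3w(x_j-x_0)
\end{equation}
satisfies $\Sigma^{(4)}_{\rm D}\neq\emptyset$ for all $0<\lambda\le\lambda_0$.
\end{theorem}

Neither the potentials nor $\lambda_0$ depend on $\rho$. With more particles the metallic region has nonempty interior.

\begin{corollary}\label{corint}
Let $\widetilde U$ and $\lambda$ be as in Theorem~\ref{thm3}. For every $n\ge4$, the set $\Sigma^{(n)}_{\rm D}$ of the model with pair potential $\widetilde U$ contains an interval of length $8(n-3)$.
\end{corollary}

The next statement concerns interactions that are both symmetric and bounded.

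\begin{corollary}\label{corwall}
Let $\widetilde U$ and $\lambda$ be as in Theorem~\ref{thm3}, and let $\cM^{(3)}_N$ denote the moments for the pair potential $\min\{\widetilde U,N\}$. There is an energy $E_c$ such that, if $p>2$ and $g(E_c)\ne0$,
\[
\lim_{N\to\infty}\,\sup_{T\ge1}\,\sup_\y\cM_N^{(3)}(p,g,T,\y)=\infty .
\]
\end{corollary}

\begin{remark}
In Theorem~\ref{thm3} the transport takes place among functions supported on positively oriented triangles, on which cyclic relabeling acts as $e^{2\pi i/3}$. This character occurs in the cyclic permutation action on $(\C^2)^{\otimes3}$, with total spin $\frac12$. Multiplying by such a spin vector and antisymmetrizing embeds our subspace, with its dynamics, in the space of three spin-$\frac12$ fermions with the spin-independent interaction $\widetilde U$.
\end{remark}

\begin{remark}
Our method needs a symmetry with a nonreal character. The representations of the symmetric group are all real, so it does not apply to two particles, nor to bounded symmetric interactions. We do not decide whether those models are localized on $\Z^2$.
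\end{remark}

\section{Construction of the interactions}\label{S:constr}

\subsection{Preliminaries}

The \emph{sides} of a triple $\x=(x_1,x_2,x_3)$ are $x_2-x_1$, $x_3-x_2$ and $x_1-x_3$. Let $\cX_3$ be the set of triples whose sides have norm $6$, $7$ or $8$ and which satisfy $\det(x_2-x_1,x_3-x_1)>0$. Two configurations are \emph{neighbors} if their $\ell^1$ distance is one.

\begin{lemma}\label{lemorient}
If $\widetilde U$ is infinite exactly when $\norm r\le5$ or $\norm r=9$, then $\ell^2(\cX_3)$ reduces $H^{(3)}$.
\end{lemma}

\begin{proof}
A step changes the norm of a side by at most one. Hence a neighbor of $\x\in\cX_3$ with $U<\infty$ again has sides of norm $6$, $7$ or $8$. The Euclidean lengths of the sides of $\x$ lie in $[6,8\sqrt2]$, so its largest angle $\gamma$ satisfies $-\frac79\le\cos\gamma\le\frac12$. The determinant is therefore at least $36\sin\gamma>18$. A step changes it by a coordinate of a side, which is at most $8$ in absolute value, so it stays positive.
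\end{proof}

Let $e=(0,1)$, and let $J(r_1,r_2)=(-r_2,r_1)$ act on all particles. Set
\[
c(x_1,x_2,x_3)=(x_3,x_1,x_2),\qquad R=cJ .
\]
For $r\in\{3,4\}$ and integers $|t|\le r$ define
\begin{equation}
\begin{aligned}
A_r(t)&=\bigl((-r,-r),(r,-r),(t,r)\bigr),& W_1&=\bigl((-3,-3),(3,-3),(0,4)\bigr),\\
W_2&=\bigl((-3,-3),(4,-3),(0,4)\bigr),& W_3&=\bigl((-4,-3),(4,-3),(0,4)\bigr).
\end{aligned}
\end{equation}
Let $\cD_3\subset\cX_3$ be the set generated from these triples by $R$ and by translations. Direct substitution gives
\begin{equation}\label{ring}
R^4=c,\qquad RA_r(-r)=A_r(r).
\end{equation}
In particular $\cD_3$ is invariant under $c$ and $J$. It contains two kinds of paths.
\begin{itemize}
\item \emph{Rings.} For fixed $r$ and $\xi\in\Z^2$, the triples $R^jA_r(t)+\xi$, with $j\in\Z/12\Z$ and $|t|\le r$, form a closed path, by \eqref{ring}.
\item \emph{Bridges.} The triples $A_3(0),W_1,W_2,W_3,A_4(0)+e$ form a path, and so do its images under the powers of $R$ and translations.
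\end{itemize}

The \emph{class} of a nonzero vector is its orbit under $J$. We write $[i,h]$ for the class of $(i,h)$, where $-h<i\le h$. Up to $R$ and translations, $\cD_3$ has $17$ elements, which we call \emph{rows}:
\[
\begin{array}{l|l|l}
\text{row}&\text{classes of the sides}&\text{private class}\\ \hline
A_r(t),\ |t|<r&[0,2r],\ [t-r,2r],\ [t+r,2r]&[t+r,2r]\\
A_r(r)&[0,2r],\ [0,2r],\ [2r,2r]&[2r,2r]\\
W_1&[0,6],\ [-3,7],\ [3,7]&[-3,7]\\
W_2&[0,7],\ [-4,7],\ [3,7]&[0,7]\\
W_3&[0,8],\ [-4,7],\ [4,7]&[4,7]
\end{array}
\]
The private class of a row occurs once in that row and in no other row.

\begin{lemma}\label{lemgraph}
\begin{enumerate}[{\rm(i)}]
\item If the sides of $\x\in\cX_3$ have the same classes as those of some row, counted with multiplicity, then $\x\in\cD_3$.
\item Two elements of $\cD_3$ are neighbors only if they are consecutive on a ring or on a bridge.
\end{enumerate}
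\end{lemma}

\begin{proof}
(i) Every row consists of a class $[0,b]$ and two classes of a common norm $h$. After applying $c$, $J$ and a translation, we may assume $\x=((0,0),(b,0),(t,v))$ with $v>0$ and $\norm{(t,v)}=\norm{(t-b,v)}=h$. If $v<h$, then $|t|=|t-b|=h$, so $b=2h\ge12$, which is false. Hence $v=h$, and the two classes are those of $(t-b,h)$ and $(t,h)$. They determine $t$, except in the row $A_r(r)$. There $t\in\{0,b\}$, and $\x$ is a translate of $A_r(\mp r)$.

(ii) Neighbors have two particles in common, and hence a side. If the class of this side occurs once in a row, then there is at most one configuration of that row with these two particles in the given positions. The only classes that occur more than once in the table are $[3,7]$, $[-4,7]$, $[0,6]$ and $[0,8]$. The first two give the edges $W_1W_2$ and $W_2W_3$.

For $[0,2r]$, normalize the common particles to $x_1=(-r,-r)$ and $x_2=(r,-r)$. The possible values of $x_3$ are $(t,r)$ with $|t|\le r$, together with $(0,4)$ if $r=3$ (from $W_1$) and $(0,3)$ if $r=4$ (from $W_3-e$). This gives the ring edges and the two end edges of the bridge.
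\end{proof}

For four particles let $\cX_4=(\Z^2)^4$. We write configurations as $(x_0;x_1,x_2,x_3)$ and call $x_j-x_0$, $j=1,2,3$, the \emph{marker vectors}. The map $c$ fixes $x_0$. Put $W_0=A_3(0)$, and let $\cD_4$ be generated by $R$ and translations from
\begin{equation}
(0;A_r(t)),\quad r\in\{3,4\},\ |t|\le r,\qquad\text{and}\qquad(e;W_i),\quad 0\le i\le3 .
\end{equation}
A step of $x_0$ leaves the triple unchanged, and a step of another particle leaves $x_0$ unchanged. By Lemma~\ref{lemgraph}(ii), the graph induced on $\cD_4$ therefore consists of the same rings, with $x_0$ at the center, and of the bridges
\[
(0;A_3(0)),\ (e;W_0),\ (e;W_1),\ (e;W_2),\ (e;W_3),\ (e;A_4(0)+e)
\]
and their images.

\subsection{Selection by pair potentials}

A function on $\cX_3$ is \emph{admissible} if it is the sum over the three sides of a real function of their classes. A function on $\cX_4$ is admissible if it has the form \eqref{U4} with real $u,w$ vanishing for $\norm r>8$. In both cases an admissible function has the form $f\cdot\nu(\x)$, with a finite vector of coefficients $f$. For $n=3$, the vector $\nu(\x)$ counts the sides of $\x$ in each class of norm $6$, $7$ or $8$. For $n=4$, it counts how often each vector of norm at most $8$ occurs as a side, and separately how often it occurs as a marker vector. The function $\nu$ takes finitely many values.

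\begin{lemma}\label{lemaff}
For $n=3,4$, the distinct vectors in $\nu(\cD_n)$ are linearly independent. If $\x\in\cX_n$ and $\nu(\x)$ lies in their affine hull, then $\x\in\cD_n$.
\end{lemma}

\begin{proof}
Let $n=3$. The private classes give independence. If $\nu(\x)$ is an affine combination of the $17$ rows, then the coefficient of a row is the multiplicity of its private class in $\x$, a nonnegative integer. So one coefficient is $1$ and the others vanish, and Lemma~\ref{lemgraph}(i) applies.

Let $n=4$. Up to $c$ and translations, $\cD_3$ has $68$ triples. Each has a side in its private class, and this vector is a side of none of the others. Each triple carries one configuration of $\cD_4$, except that $R^jA_3(0)$ carries two, namely $\ba_j=R^j(0;A_3(0))$ and $\ba_j'=R^j(e;W_0)$, $0\le j\le3$. The marker vectors of $\ba_j$ have norm $3$. Those of $\ba_j'$ are
\[
J^j(-3,-4),\qquad J^j(3,-4),\qquad J^j(0,2),
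\]
and $J^j(0,2)$ is a marker vector of no other configuration. This proves independence.

Suppose $\nu(\x)$ is an affine combination. The private sides show that the total coefficient is $1$ for one triple and $0$ for all others. The coefficient $k_j$ of $\ba_j'$ is a nonnegative integer. Hence
\[
\nu(\x)=\nu(\y)+\sum_{j=0}^3k_j\bigl(\nu(\ba_j')-\nu(\ba_j)\bigr)
\]
for some $\y\in\cD_4$. Suppose $k_j\ge1$. No $\ba_i'$ has a marker vector of norm $3$, and $\nu(\x)\ge0$. Thus $k_j=1$ and $\y$ has the marker vectors of $\ba_j$. This can hold for only one $j$, and then $\nu(\y)=\nu(\ba_j)$ and $\nu(\x)=\nu(\ba_j')$.

In every case $\nu(\x)=\nu(\y')$ for some $\y'\in\cD_4$. The marker vectors show that $\x$ is a translate of $\y'$, up to a permutation of the labels $1,2,3$. An odd permutation replaces the sides by their negatives. This changes the set of sides, since the triangle is nondegenerate. So the permutation is cyclic and $\x\in\cD_4$.
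\end{proof}

\begin{proposition}\label{propselect}
Let $n\in\{3,4\}$.
\begin{enumerate}[{\rm(i)}]
\item There are an admissible $F$ with strictly positive coefficients and a number $F_*$ such that $F=F_*$ on $\cD_n$ and $|F-F_*|\ge1$ on $\cX_n\setminus\cD_n$.
\item If $\varepsilon\colon\cD_n\to\R$ is invariant under $R$ and translations, there is an admissible $G$ with $4n+G=\varepsilon$ on $\cD_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (ii) follows from linear independence. For (i), let $\mathcal F$ be the space of those $f$ for which $f\cdot\nu$ is constant on $\cD_n$. It contains $(1,\dots,1)$. Fix $\y\in\cD_n$. If $\x\notin\cD_n$, the functional $f\mapsto f\cdot(\nu(\x)-\nu(\y))$ is not identically zero on $\mathcal F$, by Lemma~\ref{lemaff}. There are finitely many such functionals. Choose $f\in\mathcal F$ close to $(1,\dots,1)$ and outside all their kernels, and multiply it by a large constant.
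\end{proof}

\section{A Chern band for the clean cluster}\label{S:chern}

Fix $n\in\{3,4\}$ and write $\cD=\cD_n$. Given $\varepsilon$ as in Proposition~\ref{propselect}(ii), let $H_\cD$ be the operator on $\ell^2(\cD)$ with diagonal $\varepsilon$ and matrix element $-1$ between neighbors. With $\zeta=e^{2\pi i/3}$, it leaves invariant the subspace
\[
\cH_\zeta=\{\psi\in\ell^2(\cD):\ \psi(c\x)=\zeta\psi(\x)\}.
\]
Choose representatives $\bd_1,\dots,\bd_m$ for the orbits of $\cD$ under $c$ and translations; here $m=68$ or $72$. The orthonormal basis
\[
e_{\xi,i}=3^{-1/2}\sum_{l=0}^2\zeta^l\,\delta_{c^l\bd_i+\xi},\qquad \xi\in\Z^2,\ 1\le i\le m,
\]
identifies $\cH_\zeta$ with $\ell^2(\Z^2)\otimes\C^m$. The restriction of $H_\cD$ is translation invariant and of finite range, so it has a Bloch matrix.

\begin{proposition}\label{propchern}
There is a choice of $\varepsilon$ for which $H_\cD$ is invertible on $\cH_\zeta$, and the Bloch bundle of its negative spectral subspace has Chern number $\pm2$.
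\end{proposition}

\begin{proof}
\emph{Step 1: elimination of the paths.} Let $\ba_j=R^jA_3(0)$ and $\bb_j=R^jA_4(0)$, with $x_0=0$ if $n=4$. We call these configurations and their translates \emph{nodes}. Removing the nodes from $\cD$ leaves disjoint finite paths of three kinds. Up to translation they join $\ba_j$ to $\ba_{j+1}$, $\bb_j$ to $\bb_{j+1}$, and $\ba_j$ to $\bb_j+J^je$. The values of $\varepsilon$ along one path of each kind, and at $\ba_0$ and $\bb_0$, can be chosen independently.

Let $B$ be the tridiagonal matrix of such a path, of length $\ell$. If $B$ is invertible, eliminating the path by a Schur complement at energy zero produces the hopping term $-(B^{-1})_{1\ell}=-1/\det B$ between its two nodes, and real diagonal terms at these nodes. Take all diagonal entries of $B$ except the first equal to $3$. Then $\det B$ is a nonconstant affine function of the first entry, so the hopping term can be any nonzero real number. The values of $\varepsilon$ at the nodes can then be used to prescribe the diagonal terms.

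We choose the hopping terms $-1$, $1$ and $s$ for the three kinds of paths, where $s>0$ will be small. We choose the diagonal terms $\sqrt3-s^2/2$ at the nodes $\ba_j$, and $1+\sqrt3s^2/2$ at the nodes $\bb_j$. By \eqref{ring}, $\psi\in\cH_\zeta$ satisfies $\psi(\ba_{j+4}+\xi)=\zeta\psi(\ba_j+\xi)$, and likewise for $\bb_j$. The Bloch matrix of the Schur complement therefore acts on $\C^4\oplus\C^4$ as
\begin{equation}\label{hk}
h(k)=\begin{pmatrix}\sqrt3-K-\frac12s^2&sZ(k)\\[2pt] sZ(k)^*&1+K+\frac{\sqrt3}2s^2\end{pmatrix}.
\end{equation}
Here $(K\phi)(j)=\phi(j+1)+\phi(j-1)$ with $\phi(j+4)=\zeta\phi(j)$, and
\[
Z(k)=\operatorname{diag}\bigl(e^{ik\cdot J^je}\bigr)_{j=0}^3
=\operatorname{diag}\bigl(e^{ik_2},e^{-ik_1},e^{-ik_2},e^{ik_1}\bigr).
\]
The representatives $\bd_i$ can be chosen so that the eliminated block does not depend on $k$. By Lemma~\ref{lemschur}, it suffices to prove the proposition for $h(k)$.

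\emph{Step 2: reduction to two bands.} The matrix $K$ has the orthonormal eigenvectors $\phi_l(j)=\frac12e^{i(\pi/6+l\pi/2)j}$, $l\in\Z/4\Z$, with eigenvalues
\[
(\kappa_0,\kappa_1,\kappa_2,\kappa_3)=(\sqrt3,-1,-\sqrt3,1).
\]
We have $\scal{\phi_l,Z\phi_{l'}}=z_{l'-l}$, where
\[
z_0=\tfrac12(\cos k_1+\cos k_2),\qquad z_2=\tfrac12(\cos k_2-\cos k_1),\qquad
z_{\pm1}=\tfrac12(\pm\sin k_1+i\sin k_2).
\]
At $s=0$ the matrix \eqref{hk} is constant, and its kernel is spanned by $(\phi_0,0)$ and $(0,\phi_1)$. For small $s$, the block of $h(k)$ on the orthogonal complement of this kernel is homotopic, through invertible matrices, to a constant one. We apply Lemma~\ref{lemschur} again. The Schur complement is
\begin{equation}\label{two}
\begin{pmatrix}s^2f_a(k)&sz_1(k)\\ s\overline{z_1(k)}&s^2f_b(k)\end{pmatrix}+O(s^3),
\end{equation}
uniformly in $k$, where
\[
f_a=-\frac12-\sum_{l\ne1}\frac{|z_l|^2}{1+\kappa_l},\qquad
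f_b=\frac{\sqrt3}2-\sum_{l\ne0}\frac{|z_{1-l}|^2}{\sqrt3-\kappa_l}.
\]

\emph{Step 3: the gap and the degree.} The zeros of $z_1$ are the four points of $\{0,\pi\}^2$. At $(0,0)$ and $(\pi,\pi)$ we have $|z_0|=1$; at $(0,\pi)$ and $(\pi,0)$ we have $|z_2|=1$. All other $z_l$ vanish at these points. Hence
\[
(f_a,f_b)=\begin{cases}\bigl(-\frac{\sqrt3}2,\frac12\bigr)&\text{at }(0,0),\ (\pi,\pi),\\[3pt]
\bigl(\frac{\sqrt3}2,-\frac12\bigr)&\text{at }(0,\pi),\ (\pi,0).\end{cases}
\]
In a fixed neighborhood of the four points we have $f_af_b\le-\frac14$, so the determinant of \eqref{two} is at most $-\frac14s^4+O(s^5)$. Outside this neighborhood $|z_1|$ is bounded away from zero, and the determinant is $-s^2|z_1|^2+O(s^4)$. For small $s$ the determinant is thus negative for all $k$. The same holds when the error term in \eqref{two} is multiplied by any number in $[0,1]$, so this term can be dropped.

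Up to sign, the Chern number of the negative eigenline is then the degree of the map from the torus to the sphere obtained by normalizing
\[
\bigl(\operatorname{Re}z_1,\ \operatorname{Im}z_1,\ \tfrac s2(f_a-f_b)\bigr).
\]
The preimages of the north pole are $(0,\pi)$ and $(\pi,0)$. At both points the Jacobian of $k\mapsto(\sin k_1,\sin k_2)$ equals $-1$. The degree is therefore $\pm2$.
\end{proof}

\section{Extracting delocalization from the Chern number}\label{S:deloc}

Fix $\varepsilon$ as in Proposition~\ref{propchern}, and $F$, $G$ as in Proposition~\ref{propselect}. Our interaction on $\cX_n$ is
\begin{equation}
U=\Gamma F+G,
\end{equation}
with $\Gamma$ a large constant. For large $\Gamma$ all its coefficients are positive. For $n=4$ this defines $u$ and $w$. For $n=3$ it defines $\widetilde U(r)$ for $6\le\norm r\le8$, and the other values are prescribed in Theorem~\ref{thm3}. By Lemma~\ref{lemorient} we may restrict $H^{(n)}$ to $\ell^2(\cX_n)$. We measure energies from $\Gamma F_*$, take $\lambda\le1$, and write
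\[
H=H^{(n)}-\Gamma F_*=\Gamma D+Y,\qquad D=F-F_*,\qquad Y=-\Delta^{(n)}+G+\lambda V_\omega^{(n)}.
\]
For every $\omega$, the operator $H$ commutes with $c$.

\subsection{Reduction to the cluster}

Let $\Pi$ be the projection onto $\ell^2(\cD)$. For a family of matrices $A_\omega$ indexed by $\cX_n$, set
\[
\norm A_*=\sum_{\bv\in\Z^{2n}}e^{|\bv|_1}\sup_{\omega,\x}|A_\omega(\x,\x+\bv)| .
\]
This norm is submultiplicative and dominates the operator norm. The quantity $\norm Y_*$ is bounded independently of $\lambda$ and $\Gamma$. A family is \emph{covariant} if translating $\omega$ amounts to conjugation by the corresponding translation of all particles.

\begin{lemma}\label{lemreduce}
For large $\Gamma$ there are covariant self-adjoint operators $\Hs$ and $B$ on $\ell^2(\cD)$, commuting with $c$, such that
\begin{equation}\label{close}
\norm{\Hs-H_\cD}_*\le C(\lambda+\Gamma^{-1}),\qquad\norm B_*\le2,
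\end{equation}
and, for every bounded Borel function $\varphi$ supported in $(-\Gamma/2,\Gamma/2)$,
\begin{equation}\label{calc}
\varphi(\Hs)=B\,\Pi\,\varphi(H)\,\Pi\,B .
\end{equation}
\end{lemma}

\begin{proof}
On the circle $|z|=\Gamma/2$, the diagonal operator $G_0=(\Gamma D-z)^{-1}$ satisfies $\norm{G_0}_*\le2/\Gamma$ and $\Pi G_0=-\Pi/z$. The Neumann series gives
\[
(H-z)^{-1}=G_0-G_0YG_0+O(\Gamma^{-3})
\]
in the norm $\norm\cdot_*$. Let $Q=\chi_{(-\Gamma/2,\Gamma/2)}(H)$. Integrating $(H-z)^{-1}$ and $z(H-z)^{-1}$ over the circle, we get
\[
Q=\Pi+O(\Gamma^{-1}),\qquad \Pi HQ\Pi=\Pi Y\Pi+O(\Gamma^{-1}).
\]
Define $B=(\Pi Q\Pi)^{-1/2}$ on $\ell^2(\cD)$ by the binomial series, so that $B=1+O(\Gamma^{-1})$. Then $Q\Pi B$ is an isometry into the range of $Q$, and it is onto because $\norm{Q-\Pi}<1$. Hence $\Hs=B\Pi HQ\Pi B$ satisfies \eqref{calc}. The bound \eqref{close} follows from $\Pi Y\Pi=H_\cD+\lambda\Pi V_\omega^{(n)}\Pi$.
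\end{proof}

From now on $\Hs$ and $H_\cD$ are restricted to $\cH_\zeta\cong\ell^2(\Z^2)\otimes\C^m$. We fix $\Gamma$ so large and $\lambda_0$ so small that, for $\lambda\le\lambda_0$,
\begin{equation}\label{choice}
\norm{\Hs}<\Gamma/4,\qquad\norm{\Hs-H_\cD}<\tfrac12\dist(0,\sigma(H_\cD)).
\end{equation}
We also fix $\lambda\in(0,\lambda_0]$, and constants below may depend on it. For a covariant operator $A$ on $\cH_\zeta$ and $q\ge0$, let
\[
\norm A_{(q)}^2=\E\sum_{\xi\in\Z^2}\sum_{i,i'=1}^m\scal\xi^q\,|\scal{e_{\xi,i},Ae_{0,i'}}|^2 .
\]
H\"older's inequality gives
\begin{equation}\label{interp}
\norm A_{(q)}\le\norm A_{(0)}^{1-q/p}\norm A_{(p)}^{q/p},\qquad0\le q\le p .
\end{equation}

The matrix elements of $B$ obey a deterministic exponential bound. By Minkowski's inequality and covariance, multiplication by $B$ on either side is bounded for each of these norms. Moreover $\dist_H(c^l\bd_i+\xi,c^{l'}\bd_{i'})\ge\norm\xi-C$. So for $\varphi$ as in \eqref{calc},
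\begin{equation}\label{compare}
\norm{\varphi(\Hs)}_{(q)}^2\le C_q\max_{\y\in\cD}\E\sum_\x\scal{\dist_H(\x,\y)}^q|\scal{\delta_\x,\varphi(H)\delta_\y}|^2 .
\end{equation}
The maximum is over finitely many translation classes. Taking $q=0$ and using Lemma~\ref{lemwegner}, we find for every interval $I\subset(-\Gamma/2,\Gamma/2)$ that
\begin{equation}\label{wegner}
\norm{\varphi(\Hs)}_{(0)}^2\le C|I|\qquad\text{if }|\varphi|\le\chi_I .
\end{equation}
In particular, a fixed energy is almost surely not an eigenvalue of $\Hs$.

\subsection{A critical energy}

Let $X_1,X_2$ be the coordinates of $\xi$. For a covariant orthogonal projection $P$ with $\norm P_{(2)}<\infty$, set
\begin{equation}\label{chdef}
\Ch(P)=4\pi\operatorname{Im}\sum_{i=1}^m\E\scal{X_1Pe_{0,i},\,PX_2Pe_{0,i}} .
\end{equation}
Since $X_ae_{0,i}=0$, cyclicity of the trace per unit volume identifies \eqref{chdef}, up to a sign convention, with the usual noncommutative Chern number. We use the following theorem from \cite{BES}; see \cite[Chapter~6]{PS} for the matrix-valued version.

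\begin{theorem}\label{thmBES}
Let $P$ be a measurable family of orthogonal projections on $\ell^2(\Z^2)\otimes\C^m$, covariant under an ergodic action of $\Z^2$. If $\norm P_{(2)}<\infty$, then $\Ch(P)$ is an integer. If $P$ is translation invariant with a smooth symbol, $\Ch(P)$ is, up to sign, the Chern number of its Bloch bundle.
\end{theorem}

Let $P_E=\chi_{(-\infty,E]}(\Hs)$. We call $E$ \emph{regular} if there are $q>2$ and an open interval $I\ni E$ such that $\sup_{E'\in I}\norm{P_{E'}}_{(q)}<\infty$.

\begin{lemma}\label{lemcrit}
Some $E_c\in[-\Gamma/4,0]$ is not regular.
\end{lemma}

\begin{proof}
Consider the segment $H_\tau=H_\cD+\tau(\Hs-H_\cD)$, $0\le\tau\le1$. By \eqref{choice}, zero stays in a spectral gap. By \eqref{close}, the commutators $[X_a,H_\tau]$ are bounded and norm continuous in $\tau$. The Riesz formula shows that the same is true for the negative spectral projections and their commutators with $X_a$. So their Chern number is continuous in $\tau$, and hence constant by Theorem~\ref{thmBES}. Proposition~\ref{propchern} gives $\Ch(P_0)=\pm2$. On the other hand, $P_{-\Gamma/4}=0$.

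Let $E\in[-\Gamma/4,0]$ be regular and let $E'\to E$. By \eqref{wegner} and \eqref{interp}, $\norm{P_{E'}-P_E}_{(2)}\to0$. Also $P_{E'}\to P_E$ strongly, almost surely. Dominated convergence in \eqref{chdef} gives $\Ch(P_{E'})\to\Ch(P_E)$. Thus the integer $\Ch(P_E)$ is constant near every regular energy, and $[-\Gamma/4,0]$ cannot consist of regular energies.
\end{proof}

In the next proposition the moments are those of the shifted operator $H$, and we omit the superscript $(n)$.

\begin{proposition}\label{proptrans}
Let $p>2$, $0\le\alpha<\frac p2-1$, and $g(E_c)\ne0$. Then
\[
\limsup_{T\to\infty}\,T^{-\alpha}\max_{\y\in\cD}\cM(p,g,T,\y)=\infty .
\]
\end{proposition}

\begin{proof}
Suppose not. Since $H$ is real, $\mathbf M(p,g,t,\y)$ is even in $t$. Therefore
\begin{equation}\label{slow}
\int_{-T}^T\mathbf M(p,g,t,\y)\,dt\le e^2\,T\,\cM(p,g,T,\y)\le CT^{1+\alpha}
\end{equation}
for all $\y\in\cD$ and all $T\ge1$. We show that $E_c$ is regular.

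Choose $\delta\in(0,1)$ such that $[E_c-3\delta,E_c+3\delta]$ lies in $(-\Gamma/2,\Gamma/2)$ and contains no zero of $g$. Let $\theta\colon\R\to[0,1]$ be smooth, with $\theta=1$ on $(-\infty,-1]$ and $\theta=0$ on $[1,\infty)$. For $|E-E_c|<\delta$ set
\[
\eta_j=2^{-j}\delta,\qquad\theta_j(x)=\theta\Bigl(\frac{x-E}{\eta_j}\Bigr),\qquad\varphi_j=\theta_{j+1}-\theta_j .
\]
All bounds below are uniform in such $E$. The function $\varphi_j$ is supported in $[E-\eta_j,E+\eta_j]$, so by \eqref{wegner},
\begin{equation}\label{dyadic}
P_E=\theta_0(\Hs)+\sum_{j\ge0}\varphi_j(\Hs),\qquad\norm{\varphi_j(\Hs)}_{(0)}\le C\eta_j^{1/2},
\end{equation}
with convergence in $\norm\cdot_{(0)}$.

By \eqref{close}, all iterated commutators of $\Hs$ with $X_a$ are bounded. Duhamel's formula then bounds the $l$-fold commutator of $e^{it\Hs}$ with $X_a$ by $C_l\scal t^l$. Cutting off $\theta_0$ outside the spectrum and using Fourier inversion, we get $\norm{\theta_0(\Hs)}_{(p)}\le C$.

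The $l$-th derivative of $\varphi_j/g$ is bounded by $C_l\eta_j^{-l}$. Hence
\[
\varphi_j(H)=\int_\R a_j(t)\,e^{-itH}g(H)\,dt,\qquad|a_j(t)|\le C_l\,\eta_j(1+\eta_j|t|)^{-l}\quad\text{for all }l .
\]
We use \eqref{compare} and Minkowski's inequality, and then apply the Cauchy--Schwarz inequality and \eqref{slow} on the intervals $|t|\le2^i/\eta_j$, $i\ge0$. This gives
\begin{equation}\label{high}
\norm{\varphi_j(\Hs)}_{(p)}\le C\max_{\y\in\cD}\int_\R|a_j(t)|\,\mathbf M(p,g,t,\y)^{1/2}\,dt\le C\eta_j^{-\alpha/2}.
\end{equation}
Since $2(1+\alpha)<p$, there is $q>2$ with $q(1+\alpha)<p$. By \eqref{interp}, \eqref{dyadic} and \eqref{high},
\[
\norm{\varphi_j(\Hs)}_{(q)}\le C\eta_j^{\frac12\left(1-\frac{q(1+\alpha)}p\right)} .
\]
This is summable in $j$, so $\norm{P_E}_{(q)}\le C$ for $|E-E_c|<\delta$. This contradicts the choice of $E_c$.
\end{proof}

\subsection{Completing the proofs}

Proposition~\ref{proptrans} says that $\Gamma F_*+E_c\in\Sigma^{(n)}_{\rm D}$ for $n=3,4$. This proves Theorems~\ref{thm3} and~\ref{thm4}. In the proofs of the corollaries we undo the shift and write $E_c$ for this energy, with $n=3$.

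\begin{proof}[Proof of Corollary~\ref{corint}]
Let $\mu$ be the $(n-3)$-fold convolution of the one-particle density of states measure. The almost sure one-particle spectrum is $[0,8]+\lambda\operatorname{supp}\rho$, so $\operatorname{supp}\mu$ contains an interval of length $8(n-3)$. We show that $E_c+\operatorname{supp}\mu\subset\Sigma^{(n)}_{\rm D}$.

Fix $\y'\in\cD_3$ and put $\y_L=(\y',Le,2Le,\dots,(n-3)Le)$. Let $H^\otimes$ be the tensor sum of $H^{(3)}$ and $n-3$ copies of $H^{(1)}$, all with independent potentials, and let $\y_0=(\y',0,\dots,0)$. For a fixed polynomial $\varphi$, a fixed displacement $\bv$, and large $L$, the random variables
\[
\scal{\delta_{\y_L+\bv},\varphi(H^{(n)})\delta_{\y_L}}\quad\text{and}\quad\scal{\delta_{\y_0+\bv},\varphi(H^{\otimes})\delta_{\y_0}}
\]
have the same law. By polynomial approximation, the second moment of the first converges to that of the second for $\varphi(x)=e^{-itx}g(x)$. For large $L$ we also have $\dist_H(\y_L+\bv,\y_L)\ge\dist_H(\y'+\bv',\y')$, where $\bv'$ consists of the first three components of $\bv$. Fatou's lemma and the spectral theorem for the extra particles now give
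\begin{equation}\label{spectator}
\sup_\y\cM^{(n)}(p,g,T,\y)\ge\int\cM^{(3)}\bigl(p,g(\cdot+E'),T,\y'\bigr)\,d\mu(E').
\end{equation}

Let $E\in E_c+\operatorname{supp}\mu$ and $g(E)\ne0$. Suppose the left side of \eqref{spectator} is $O(T^\alpha)$ with $0\le\alpha<\frac p2-1$, and choose $\alpha'\in(\alpha,\frac p2-1)$. Then for $\mu$-almost every $E'$,
\[
\sum_{j\ge0}2^{-j\alpha'}\max_{\y'\in\cD_3}\cM^{(3)}\bigl(p,g(\cdot+E'),2^j,\y'\bigr)<\infty .
\]
The set $\{E':g(E_c+E')\ne0\}$ is open and meets $\operatorname{supp}\mu$, so it contains such an $E'$. The moment at time $T\in[2^{j-1},2^j]$ is at most twice the moment at time $2^j$. Hence the three-particle moments for $g(\cdot+E')$ are $O(T^{\alpha'})$, contrary to Proposition~\ref{proptrans}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corwall}]
Let $H_N$ be the operator with pair potential $\min\{\widetilde U,N\}$. For large $N$, its block on $\ell^2(\{U<\infty\})$ is $H^{(3)}$. The complementary block is at least $N$, and the off-diagonal blocks do not depend on $N$. By the Schur complement formula, $(H_N-i)^{-1}\to(H^{(3)}-i)^{-1}\oplus0$ in norm. Hence $e^{-itH_N}g(H_N)\delta_\y\to e^{-itH^{(3)}}g(H^{(3)})\delta_\y$ for $\y\in\cD_3$. Fatou's lemma gives
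\[
\liminf_{N\to\infty}\cM_N^{(3)}(p,g,T,\y)\ge\cM^{(3)}(p,g,T,\y).
\]
The right side is unbounded in $T$ for some $\y\in\cD_3$, by Proposition~\ref{proptrans}.
\end{proof}

\begin{remark}
The metallic energy in Theorem~\ref{thm4} is not inherited from a subsystem. Split the four particles into two or more groups and switch off the interaction between different groups. The resulting $F$ takes only values that the original $F$ takes at configurations outside $\cD_4$, as one sees by moving the groups far apart. The spectrum of the decoupled operator thus lies at distance at least $\Gamma-C$ from $\Gamma F_*$, while the metallic energy lies within $\Gamma/4$ of it.
\end{remark}

\appendix

\section{Wegner estimate}

\begin{lemma}\label{lemwegner}
For every $\x\in\cX_n$ and every bounded interval $I$,
\[
\E\scal{\delta_\x,\chi_I(H)\delta_\x}\le C\norm\rho_\infty\lambda^{-1}|I| .
\]
\end{lemma}

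\begin{proof}
We use spectral averaging \cite{CH}: if $A$ is self-adjoint and $W\ge0$ is bounded, then
\[
\int_\R\scal{W^{1/2}\psi,\chi_I(A+tW)W^{1/2}\psi}\,dt\le C|I|\,\norm\psi^2 .
\]
Let $a=x_1$, and let $W$ be multiplication by the number of particles at $a$. Then $H=A+\lambda\omega_aW$ with $A$ independent of $\omega_a$, and $\delta_\x=W^{1/2}\psi$ with $\norm\psi\le1$. Integrate over $\omega_a$ first.
\end{proof}

\section{Schur complements and Chern numbers}

For a continuous family $h(k)$ of invertible Hermitian matrices on the two-torus, let $\Ch_-(h)$ be the Chern number of the bundle of negative spectral subspaces. It is invariant under homotopies of such families, and additive under direct sums.

\begin{lemma}\label{lemschur}
Let $h=\left(\begin{smallmatrix}h_{11}&h_{12}\\h_{12}^*&h_{22}\end{smallmatrix}\right)$ be a continuous Hermitian family with $h_{22}(k)$ invertible for all $k$, and let $S=h_{11}-h_{12}h_{22}^{-1}h_{12}^*$. Then $h(k)$ is invertible if and only if $S(k)$ is. If this holds for all $k$, then
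\[
\Ch_-(h)=\Ch_-(S)+\Ch_-(h_{22}).
\]
\end{lemma}

\begin{proof}
Let $L_\tau=\left(\begin{smallmatrix}1&0\\ \tau h_{22}^{-1}h_{12}^*&1\end{smallmatrix}\right)$, which is invertible. The path $L_\tau^*(S\oplus h_{22})L_\tau$, $0\le\tau\le1$, joins $S\oplus h_{22}$ to $h$.
\end{proof}

\begin{thebibliography}{VDMB}

\bibitem[AALR]{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan, Scaling theory of localization: absence of quantum diffusion in two dimensions, Phys. Rev. Lett. 42 (1979), 673--676.

\bibitem[AW]{AW} M. Aizenman, S. Warzel, Localization bounds for multiparticle systems, Comm. Math. Phys. 290 (2009), 903--934.

\bibitem[BES]{BES} J. Bellissard, A. van Elst, H. Schulz-Baldes, The noncommutative geometry of the quantum Hall effect, J. Math. Phys. 35 (1994), 5373--5451.

\bibitem[CS]{CS} V. Chulaevsky, Y. Suhov, Multi-particle Anderson localisation: induction on the number of particles, Math. Phys. Anal. Geom. 12 (2009), 117--139.

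\bibitem[CH]{CH} J.-M. Combes, P. D. Hislop, Localization for some continuous, random Hamiltonians in $d$-dimensions, J. Funct. Anal. 124 (1994), 149--180.

\bibitem[Do]{Do} O. N. Dorokhov, Localization of two bound particles in a one-dimensional random potential, Sov. Phys. JETP 71 (1990), 360.

\bibitem[GK]{GK} F. Germinet, A. Klein, A characterization of the Anderson metal-insulator transport transition, Duke Math. J. 124 (2004), 309--350.

\bibitem[GKS]{GKS} F. Germinet, A. Klein, J. H. Schenker, Dynamical delocalization in random Landau Hamiltonians, Ann. of Math. 166 (2007), 215--244.

\bibitem[Im]{Im} Y. Imry, Coherent propagation of two interacting particles in a random potential, Europhys. Lett. 30 (1995), 405.

\bibitem[KN1]{KN1} A. Klein, S. T. Nguyen, The bootstrap multiscale analysis for the multi-particle Anderson model, J. Stat. Phys. 151 (2013), 938--973.

\bibitem[KN2]{KN2} A. Klein, S. T. Nguyen, Bootstrap multiscale analysis and localization for multi-particle continuous Anderson Hamiltonians, J. Spectr. Theory 5 (2015), 399--444.

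\bibitem[KNR]{KNR} A. Klein, S. T. Nguyen, C. Rojas-Molina, Characterization of the metal-insulator transport transition for the two-particle Anderson model, arXiv:1604.03312.

\bibitem[O1]{O3} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.

\bibitem[OC]{OC} M. Ortu\~no, E. Cuevas, Localized to extended states transition for two interacting particles in a two-dimensional random potential, Europhys. Lett. 46 (1999), 224.

\bibitem[PRR]{PRR} G. Panati, C. Rojas-Molina, V. Rossi, Dynamical delocalization in disordered 2D Chern insulators, arXiv:2604.27194.

\bibitem[PS]{PS} E. Prodan, H. Schulz-Baldes, Bulk and Boundary Invariants for Complex Topological Insulators, Springer, 2016.

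\bibitem[QWZ]{QWZ} X.-L. Qi, Y.-S. Wu, S.-C. Zhang, Topological quantization of the spin Hall effect in two-dimensional paramagnetic semiconductors, Phys. Rev. B 74 (2006), 085308.

\bibitem[SPGD]{SPGD} G. Salerno, G. Palumbo, N. Goldman, M. Di Liberto, Interaction-induced lattices for bound states: designing flat bands, quantized pumps, and higher-order topological insulators for doublons, Phys. Rev. Research 2 (2020), 013348.

\bibitem[Sh]{Sh} D. L. Shepelyansky, Coherent propagation of two interacting particles in a random potential, Phys. Rev. Lett. 73 (1994), 2607--2610.

\bibitem[SO]{SO} F. Stellin, G. Orso, Absence of two-body delocalization transitions in the two-dimensional Anderson-Hubbard model, Phys. Rev. B 102 (2020), 144201.

\bibitem[VDMB]{VDMB} J. Vidal, B. Dou\c cot, R. Mosseri, P. Butaud, Interaction induced delocalization for two particles in a periodic potential, Phys. Rev. Lett. 85 (2000), 3906--3909.

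\end{thebibliography}

\end{document}
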